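# Torsion and dependence on the characteristic in Heegaard Floer and lattice homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite abelian group is a direct summand of the knot Floer homology of a knot in $S^3$, of the Heegaard Floer homology of an integer homology sphere, and of the lattice cohomology of a normal surface singularity. The concordance homomorphisms $\tau$ defined over the different prime fields are linearly independent. So are the correction terms $d$ of homology spheres, and we determine their joint range. The main tool is a Heegaard diagram whose Floer complex contains the independence complex of any given graph.

## 1. Introduction

Némethi [N2] defined the lattice cohomology of a negative definite plumbing as the integral cohomology of a sequence of finite cubical complexes. He conjectured that, for rational homology spheres, it equals Heegaard Floer homology as a $\mathbb Z[U]$-module. For almost rational graphs this holds, and the groups are free abelian [OS7, N1]. Zemke [Z] proved the isomorphism for all plumbing trees with $\mathbb F_2$ coefficients.

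Cell complexes can have arbitrary torsion. This raises a basic question for both theories: do the integral groups contain more than can be seen over one field?

Jabuka and Mark [JM] found torsion in $HF^+$ and $HF^\infty$ of $\Sigma_g\times S^1$ for $g\ge3$. These manifolds have $b_1\geq 7$, and the corresponding groups $\widehat{HF}$ are free. To my knowledge, no torsion was known in the Heegaard Floer homology of a rational homology sphere, in the knot Floer homology of a knot in $S^3$, or in the lattice cohomology of a plumbing tree. Nor was it known whether $\tau$ or $d$ depends on the field. The dependence of the monopole analogue of $d$ is discussed in [Fr]. Rasmussen's invariant from Khovanov homology is known to depend on the field; see [LZ].

**Theorem A.** For every finite abelian group $A$ there is a knot $K\subset S^3$ such that $A$ is a direct summand of each of
$$\widehat{HFK}(K,g(K);\mathbb Z),\qquad \widehat{HF}(S^3_1(K);\mathbb Z),\qquad HF^+(S^3_1(K);\mathbb Z).$$

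Let $q$ range over $0$ and the primes, and put $\mathbb F_0=\mathbb Q$. Write $\tau_q$ for the concordance homomorphism of [OS3, R] and $d_q$ for the correction term of [OS4], both defined over $\mathbb F_q$.

**Theorem B.**

1. The homomorphisms $\tau_0,\tau_2,\tau_3,\tau_5,\dots$ are linearly independent. For every prime $p$ there is a knot $J_p\subset S^3$ with $\tau_p(J_p)=1$ and $\tau_q(J_p)\le0$ for all $q\ne p$.
2. For every prime $p$ there is an integer homology sphere $Y_p$ with $d_p(Y_p)=2$ and $d_q(Y_p)=0$ for all $q\ne p$. A sequence $(n_q)$ of even integers equals $(d_q(Y))$ for some integer homology sphere $Y$ if and only if $n_q=n_0$ for all but finitely many $q$.

The sequences in (2) form a free abelian group of infinite rank. Thus correction terms alone recover the theorem of Dai, Hom, Stoffregen and Truong [DHST] that the homology cobordism group has a $\mathbb Z^\infty$ summand.

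**Theorem C.** For every finite abelian group $A$ there is a negative definite plumbing tree of spheres $\Gamma$, with canonical class $K_\Gamma$, such that $A$ is a direct summand of $\mathbb H^3(\Gamma,K_\Gamma)$.

Such a tree is the resolution graph of a normal surface singularity whose link is a rational homology sphere. So Némethi's conjecture over $\mathbb Z$ predicts torsion of every order for singularity links. We do not prove that conjecture, and the manifolds in Theorems A and B are not claimed to be singularity links.

**Conventions.** Coefficients are in $\mathbb Z$ unless specified. We use sutured Floer homology $SFH$ as defined in [J1]. All sutured manifolds whose Floer homology we use have $H_2=0$, so their diagrams are admissible.

We need only one count of holomorphic discs. Suppose that a domain from $\mathbf x$ to $\mathbf y$ is an embedded polygon with convex corners and contains no other points of $\mathbf x$ or $\mathbf y$. Then it has Maslov index one and contributes $\pm1$ to the differential [R, §9].

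## 2. The Heegaard diagram of a graph

Let $G$ be a finite simple graph. A set of vertices is *independent* if no two of its elements are adjacent. The independent sets form a simplicial complex $\operatorname{Ind}(G)$. Let $C(G)$ be its augmented cochain complex. Its basis consists of the independent sets $S$, including $\emptyset$, and
$$\partial S=\sum_v\pm\,(S\cup\{v\}),$$
where the sum is over the $v\notin S$ with $S\cup\{v\}$ independent. (Independence complexes of a restricted class of graphs appear in extreme Khovanov homology [GMS].)

The barycentric subdivision of any finite simplicial complex $X$ has the form $\operatorname{Ind}(G)$. The vertices of $G$ are the faces of $X$, and edges join incomparable faces. If $X$ is not contractible, then $G$ has no isolated vertex, since otherwise $\operatorname{Ind}(G)$ would be a cone.

**Construction.** Let $G$ have no isolated vertex, and choose a cyclic order of the edges at each vertex. If the edges at $v$ are $e_1,\dots,e_d$, take an oriented $2d$-gon $P_v$ whose corners, in order, are
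$$x_{e_1},\ y_{v,e_1},\ x_{e_2},\ y_{v,e_2},\ \dots,\ x_{e_d},\ y_{v,e_d}.$$
Label the side from $x_{e_i}$ to $y_{v,e_i}$ by $\alpha_{e_i}$. Label the side from $y_{v,e_i}$ to $x_{e_{i+1}}$ by $\beta_{e_{i+1}}$, with indices modulo $d$.

For each edge $e=vv'$, identify the two corners called $x_e$, placing $P_v$ and $P_{v'}$ in opposite quadrants. The union $P$ of the polygons is homotopy equivalent to $G$. Thicken it to an oriented surface.

The two sides labelled $\alpha_e$ form an arc through $x_e$. Extend it at both ends to the boundary of the surface, and close it up over a new band used by no other curve. Do the same for $\beta_e$. Finally attach further bands, carrying no curves, so that the resulting oriented surface $\Sigma_G$ and its boundary are connected and
$$h:=\operatorname{genus}(\Sigma_G)-|E(G)|\ge2 .$$

This is a balanced sutured diagram $\mathcal H_G=(\Sigma_G,\boldsymbol\alpha,\boldsymbol\beta)$. Its intersection points are
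$$x_e\in\alpha_e\cap\beta_e,\qquad y_{v,e_i}\in\alpha_{e_i}\cap\beta_{e_{i+1}}.$$
The regions that miss $\partial\Sigma_G$ are exactly the $P_v$. We orient $\Sigma_G$ so that each $P_v$, as a domain, goes from its $x$-corners to its $y$-corners.

Let $M_G$ be the sutured manifold defined by $\mathcal H_G$. Each 2-handle cancels the 1-handle of $\Sigma_G\times[0,1]$ given by its own band. Hence **$M_G$ is a handlebody**. It has one suture, which divides its boundary into surfaces $R_\pm$ of genus $h$.

Let $\mathbf x_\emptyset=\{x_e\}_e$. For an independent set $S$, let $\mathbf x_S$ be the generator obtained by replacing the $x$-corners of $P_v$ with its $y$-corners for every $v\in S$.

**Proposition 2.1.** The generators connected to $\mathbf x_\emptyset$ by a domain are exactly the $\mathbf x_S$. They span a direct summand of the sutured Floer complex, isomorphic to $C(G)$ by a map $S\mapsto\pm\mathbf x_S$.

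*Proof.* Suppose that $\sum n_vP_v$ connects $\mathbf x_\emptyset$ to $\mathbf y$. The corner condition at $y_{v,e}$ says that $n_v$ is $1$ if $y_{v,e}\in\mathbf y$ and $0$ otherwise. The condition at $x_e$, for $e=vv'$, says that $n_v+n_{v'}$ is $0$ if $x_e\in\mathbf y$ and $1$ otherwise. So $S=\{v:n_v=1\}$ is independent and $\mathbf y=\mathbf x_S$. This gives the first assertion and the splitting.

The unique domain from $\mathbf x_S$ to $\mathbf x_T$ is $\sum_{v\in T}P_v-\sum_{v\in S}P_v$. It is nonnegative only when $S\subset T$. If $T=S\cup\{v\}$, it is an empty embedded polygon, so it has index one and contributes $\pm1$. In general its index is $|T|-|S|$, by additivity. Thus the differential agrees with that of $C(G)$ up to signs.

Let $\epsilon(S,v)$ be the ratio of the two signs of the arrow $S\to S\cup\{v\}$. Since $\partial^2=0$ in both complexes,
$$\epsilon(S,u)\,\epsilon(S\cup\{u\},v)=\epsilon(S,v)\,\epsilon(S\cup\{v\},u)$$
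whenever $S\cup\{u,v\}$ is independent. The product of the $\epsilon$'s along a chain from $\emptyset$ to $S$ is therefore independent of the order in which vertices are added. Multiplying $\mathbf x_S$ by this product identifies the complexes. ∎

## 3. Proof of Theorem A

We may assume $A\neq0$. Choose a finite complex $X$ with $H^2(X)\cong A$, for example a wedge of Moore spaces, and a graph $G$ with $\operatorname{Ind}(G)\cong X$. Put $M=M_G$. By Proposition 2.1, $A$ is a summand of $SFH(M)$.

**Lemma 3.1.** For every $r$ there is an embedding $M\subset S^3$ whose complement $M'$ is a handlebody with $r\le|H_1(M',R_-)|<\infty$.

*Proof.* The symplectic lattice $V=H_1(\partial M)$ is the orthogonal sum of $\Lambda_\pm=H_1(R_\pm)$, each of rank $2h$. Start with a standard Heegaard embedding. Choose a symplectic basis $m_i,l_i$ of $V$ such that the $m_i$ bound discs in $M$ and the $l_i$ bound discs in $M'$.

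There are discs in $M$ with boundary classes $m_i$ and $m_i+m_j$. Precompose the embedding with twists along these discs. The kernel of $V\to H_1(M')$ can then be made equal to
$$L_B=\operatorname{span}\Big\{l_i+\sum_jB_{ij}m_j\Big\}$$
for any symmetric integer matrix $B$. The group $H_1(M',R_-)=V/(L_B+\Lambda_-)$ has a square presentation matrix. Its determinant $f(B)$ is a polynomial in the entries of $B$.

This polynomial is not zero. Indeed, the graph of an antisymplectic isomorphism $\Lambda_+\to\Lambda_-$ is a Lagrangian transverse to $\Lambda_-$, and the $L_B$ with $B$ real are dense among real Lagrangians.

It also has a real zero. Since $\Lambda_-$ is not isotropic, it contains a vector $\sum a_il_i+\sum b_im_i$ with $a\ne0$. Any real symmetric $B$ with $Ba=b$ has $f(B)=0$.

So $f$ is nonconstant, and hence unbounded on integer points. ∎

### The knot

Apply the lemma with $r=2h$, and let $K\subset S^3$ be the suture of $M$. Then $R_+$ is a Seifert surface for $K$. We use two results of Juhász [J2, Theorems 1.3 and 1.5].

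* For a Seifert surface $R$ of $K$, the sutured complement $S^3(R)$ satisfies $SFH(S^3(R))\cong\widehat{HFK}(K,g(R))$.
* Decompose a balanced sutured manifold along a surface that has no closed components and no boundary circle contained in $R_+\cup R_-$. Then $SFH$ of the result is a direct summand of $SFH$ of the original.

The surface $R_-$ lies in $S^3(R_+)$, with boundary the core of the sutured annulus. Decomposing along it gives $M\sqcup M'$, each with suture $K$. By the Künneth theorem, $SFH(M)\otimes SFH(M')$ is a summand of $\widehat{HFK}(K,h)$.

The Euler characteristic of $SFH(M')$ is, up to sign, the determinant of the intersection matrix of a sutured diagram for $M'$. This matrix or its transpose presents $H_1(M',R_-)$. So $SFH(M')$ has rank at least $2h$, and
$$A^{2h}\text{ is a direct summand of }\widehat{HFK}(K,h).\tag{3.1}$$
By the adjunction inequality, $g(K)=h$ and $\widehat{HFK}(K,s)=0$ for $s>h$.

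### A large surgery

Let $\mathcal C=CFK^\infty(K)$, with its filtrations $i,j$, and put
$$\mathcal A^+=\mathcal C\{\max(i,j-h+1)\ge0\},\qquad \widehat{\mathcal A}=\mathcal C\{\max(i,j-h+1)=0\}.$$
The large surgery formula [OS2, §4] applies to slopes at least $2g(K)-1$. It identifies the homologies of these complexes with one $\mathrm{Spin}^c$ summand of $HF^+(S^3_{2h}(K))$ and of $\widehat{HF}(S^3_{2h}(K))$, respectively.

Consider the subcomplexes
$$T_0=\mathcal C\{i<0,\ j=h-1\}\ \subset\ T=\mathcal C\{i<0,\ j\ge h-1\}\ \subset\ \mathcal A^+ .$$
The piece of $\mathcal C$ in bidegree $(i,j)$ has homology $\widehat{HFK}(K,j-i)$. Within $T$ this vanishes except at $(-1,h-1)$. Hence $H(T_0)\cong H(T)\cong\widehat{HFK}(K,h)$. Since $U$ kills $T_0$, it acts as zero on $H(T)$.

The quotient $\mathcal A^+/T$ has homology $HF^+(S^3)$, on which $U$ is surjective. The connecting homomorphism commutes with $U$, so it vanishes. This gives
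$$0\to H(T)\to H(\mathcal A^+)\to HF^+(S^3)\to0,$$
which splits over $\mathbb Z$ because the last group is free. Since $T_0\subset\widehat{\mathcal A}$, this split injection factors through $H(\widehat{\mathcal A})$. By (3.1), $A^{2h}$ is a summand of both $HF^+$ and $\widehat{HF}$ of $S^3_{2h}(K)$.

### Descent to slope one

For $n\ge1$ we use the exact triangles [OS1, §9], in both versions,
$$\cdots\to HF(S^3)\to HF(S^3_n(K))\to HF(S^3_{n+1}(K))\to HF(S^3)\to\cdots .$$

For $HF^+$ the first map is zero. It is a signed sum of maps induced by a cobordism with $b_2^+=1$. Such maps vanish on $HF^\infty$ [OS5, Lemma 8.2], and $HF^\infty(S^3)$ surjects onto $HF^+(S^3)$. So the groups $HF^+(S^3_n(K))$ have isomorphic torsion subgroups for all $n\geq1$. These subgroups are direct summands, since the groups are finitely generated in each degree. This proves the assertion for $HF^+$.

Write $H_n=\widehat{HF}(S^3_n(K))$. The triangle shows that $H_{n+1}$ is the direct sum of a free abelian group and $H_n/N$, where $N$ is cyclic. Suppose that $(\mathbb Z/p^k)^r$ is a summand of $H_n/N$. Lifting to $H_n$ and multiplying by $p^k$ defines a homomorphism
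$$(\mathbb Z/p^k)^r\to N/p^kN .$$
The target is a cyclic $p$-group, so after a change of basis this map kills $r-1$ basis elements. These elements have lifts of order $p^k$. Therefore $(\mathbb Z/p^k)^{r-1}$ is a summand of $H_n$.

Thus each of the $2h-1$ steps from $H_{2h}$ to $H_1$ loses at most one copy of each $\mathbb Z/p^k$. Starting from $A^{2h}$, a summand $A$ remains. ∎

## 4. From many basepoints to a knot

A *marked diagram* $(\mathcal H,Z)$ consists of an ordinary pointed Heegaard diagram $\mathcal H=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,w)$ for $S^3$ and a finite set $Z$ of further points off the curves. For a point $z$ off the curves, define a function $a_z$ on generators, up to an additive constant, by
$$a_z(\mathbf x)-a_z(\mathbf y)=n_z(D)-n_w(D),$$
where $D$ is any domain from $\mathbf x$ to $\mathbf y$. By positivity, $a_Z=\sum_{z\in Z}a_z$ filters $\widehat{CF}(\mathcal H)$.

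Let $\tau_q(\mathcal H,Z)$ be the least $t$ such that $\{a_Z\le t\}\otimes\mathbb F_q$ contains a cycle generating $\widehat{HF}(S^3;\mathbb F_q)$. The difference
$$\delta_q(\mathcal H,Z)=\tau_q(\mathcal H,Z)-\tau_0(\mathcal H,Z)$$
does not depend on the additive constant. If $Z=\{z\}$, we have a doubly pointed diagram of a knot $K\subset S^3$, and $\delta_q=\tau_q(K)-\tau_0(K)$.

Isotopies, handleslides and stabilizations that miss $Z\cup\{w\}$ preserve the filtered homotopy type, and hence $\delta_q$. The proof for two basepoints [OS2, §3] applies unchanged, because the discs and polygons defining the maps and homotopies have nonnegative multiplicity at every marked point. This is also a case of the invariance theorem of [AE].

**Proposition 4.1.** Let $|Z|=k\geq1$. For every $m\ge1$ there is a knot $K_m\subset S^3$ such that, for all $q$,
$$\big|\tau_q(K_m)-\tau_0(K_m)-m\,\delta_q(\mathcal H,Z)\big|\le k-1 .$$

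The proof uses two modifications of a diagram.

**Tubes.** Take an arc from $w$ to $z\in Z$ missing the $\beta$-curves and the other marked points. Attach a tube with feet on the arc near its two ends, and reroute the arc over the tube. Add the belt circle as a new $\alpha$-curve. Add a new $\beta$-curve, disjoint from the rerouted arc, that runs over the tube and returns along the abandoned part of the arc.

This is a stabilization near $w$, followed by moving one foot along the arc. Each passage of the foot across an $\alpha$-curve is a handleslide. So $\delta_q$ is unchanged. The rerouted arc meets the curves just once, in an $\alpha$-curve. We call it an arc of *type $\alpha$*. Arcs of type $\beta$ are constructed symmetrically.

Since $\Sigma\setminus\boldsymbol\beta$ is connected, we can produce arcs of type $\alpha$ to all points of $Z$ at once, disjoint except at $w$, in any prescribed cyclic order at $w$. We can also produce one arc of type $\alpha$ and then a disjoint arc of type $\beta$. Indeed, the first arc forms two slits in $\Sigma\setminus\boldsymbol\alpha$, and these do not disconnect it.

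**Fingers.** Suppose that an arc from $z_1$ to $z_2$ crosses one $\alpha$-curve, then runs through the region of $w$, and then crosses one $\beta$-curve. Push a finger of the $\alpha$-curve along the arc, just across the $\beta$-curve, missing all marked points. This creates a small bigon. Let $z$ be a point in it.

**Lemma 4.2.** If $|Z|\ge2$, there is a marked diagram $(\mathcal H',Z')$ with $|Z'|=|Z|-1$ and $|\delta_q(\mathcal H',Z')-\delta_q(\mathcal H,Z)|\le1$ for all $q$.

*Proof.* Construct an arc of type $\alpha$ to $z_1$ and an arc of type $\beta$ to $z_2$. Push their union slightly off $w$, and make the finger move along it. Let $c$ be the corner of the new bigon on the side of $w$. The four quadrants at $c$ lie, in cyclic order, in the regions of $w,z_1,z,z_2$. The corner condition at $c$ gives
$$a_z=a_{z_1}+a_{z_2}\pm\mathbf 1_c+\text{const},$$
where $\mathbf 1_c(\mathbf x)$ is $1$ if $c\in\mathbf x$ and $0$ otherwise.

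Replace $z_1,z_2$ by $z$. After normalization, $a_{Z'}-a_Z$ takes values in $\{0,1\}$. So each $\tau_q$ changes by $0$ or $1$. ∎

**Lemma 4.3.** If $|Z_1|=|Z_2|=k$, there is a marked diagram $(\mathcal H,Z)$ with $|Z|=k$ and
$$\delta_q(\mathcal H,Z)=\delta_q(\mathcal H_1,Z_1)+\delta_q(\mathcal H_2,Z_2)\quad\text{for all }q.$$

*Proof.* Write $Z_i=\{z^i_1,\dots,z^i_k\}$. Construct arcs of type $\alpha$ in $\mathcal H_1$ and of type $\beta$ in $\mathcal H_2$. Form the connected sum at the basepoints so that the arcs join into $k$ disjoint arcs from $z_j^1$ to $z_j^2$. Put $w$ on the neck, off these arcs.

The complex, filtered by $a_{Z_1\cup Z_2}$, is the tensor product of the two filtered complexes. Over a field, $\tau$ is additive under such products, as in [OS3, §3]. So the marked set $Z_1\cup Z_2$ has the required value of $\delta_q$.

Make finger moves along all $k$ arcs, and let $Z=\{z_1,\dots,z_k\}$ consist of points in the new bigons. The $\alpha$-curves of $\mathcal H_2$ still meet only $\beta$-curves of $\mathcal H_2$, so in any generator they occupy all of those curves. Hence no generator contains a new intersection point.

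Let $D$ connect two generators before the finger moves, with $n_w(D)=0$. The corresponding domain afterwards is obtained by adding $n_{z_j^1}(D)$ times the $j$th finger, for each $j$. Its multiplicity at $z_j$ is $n_{z_j^1}(D)+n_{z_j^2}(D)$. Therefore $a_Z=a_{Z_1\cup Z_2}$. ∎

*Proof of Proposition 4.1.* Apply Lemma 4.3 $m-1$ times. This multiplies $\delta_q$ by $m$ and keeps $k$ marked points. Then apply Lemma 4.2 $k-1$ times. ∎

## 5. A marked diagram that detects one prime

Fix a prime $p$.

**Proposition 5.1.** There is a marked diagram with $\delta_p=1$ and $\delta_q=0$ for all $q\ne p$.

We construct a graph $G$ for which $M_G$ is a product sutured manifold, but for which deleting certain vertices exposes $p$-torsion. We then complete $\mathcal H_G$ to a diagram of $S^3$.

### The graph

A maximal independent set $\sigma$ of a graph $G$ is a cycle in $C(G)$. Call it *$q$-essential in $G$* if its class in the homology of $C(G)\otimes\mathbb F_q$ is nonzero.

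Triangulate the Moore space $X=S^1\cup_pe^2$. Choose a triangle $t$, and attach a cone on $\partial t$ with apex $o$. Write the barycentric subdivision of the result as $\operatorname{Ind}(G_0)$, and let $\sigma$ be one of its triangles inside $t$. Then $o\notin\sigma$, and
$$\sigma\text{ is $q$-essential in }G_0\text{ for all }q;\qquad \sigma\text{ is $q$-essential in }G_0-o\iff q=p.\tag{5.1}$$
For the first assertion, evaluate $\sigma$ on the sphere formed by $t$ and the cone. For the second, $\operatorname{Ind}(G_0-o)$ deformation retracts to $X$, and $\sigma$ generates $H^2(X)=\mathbb Z/p$.

Subdividing an edge with three new vertices suspends the independence complex [Cs]. We need to follow the class of $\sigma$ through this operation.

**Lemma 5.2.** Let $\sigma$ be a maximal independent set of a graph $G$, and let $o\notin\sigma$. Let $vv'$ be an edge, named so that $v'\notin\sigma$. Form $G'$ by replacing it with a path $v,a,b,c,v'$. Put $\sigma'=\sigma\cup\{c\}$ if $v\in\sigma$, and $\sigma'=\sigma\cup\{b\}$ otherwise.

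Then $\sigma'$ is a maximal independent set of $G'$. It is $q$-essential in $G'$ if and only if $\sigma$ is $q$-essential in $G$. The same holds for $G'-o$ and $G-o$.

*Proof.* Independence and maximality are immediate. In $C(G')$, the sets containing both $v$ and $v'$ span a subcomplex. It is acyclic, because adding $b$ exhibits it as the cone of an isomorphism. Let $\overline C$ be the quotient.

The sets containing $b$ span a subcomplex of $\overline C$, isomorphic to $C(G)$ by $S\mapsto\pm(S\cup\{b\})$. The quotient by this subcomplex is acyclic. To see this, filter it by $|S\cap V(G)|$. The graded pieces are sums of complexes of all subsets of $\{a\}$, of $\{c\}$, or of $\{a,c\}$.

So $C(G)$ and $C(G')$ are both quasi-isomorphic to $\overline C$, over every field, and $\sigma$ maps to $\pm(\sigma\cup\{b\})$. If $v\in\sigma$, then in $\overline C$
$$\partial\sigma=\pm(\sigma\cup\{b\})\pm(\sigma\cup\{c\}).$$
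In both cases, therefore, the class of $\sigma$ corresponds to that of $\pm\sigma'$. The same argument works using only sets that omit $o$. ∎

Apply the lemma to each edge of $G_0$. We obtain a graph $G_1$ and a maximal independent set $I$ satisfying (5.1) in place of $G_0$ and $\sigma$. The interior of each subdivided edge contains exactly one vertex of $I$.

Form $G$ from $G_1$ by attaching a leaf $u^*$ to every $u\in I$. Put
$$W=\{o\}\cup\{u^*:u\in I\}.$$
The set $I$ is still a maximal independent set.

Order the vertices of $G_0$ linearly, and direct each subdivided edge from its smaller to its larger end. Let $u$ be the vertex of $I$ in its interior. There are three edges at $u$: the edge $\ell=uu^*$, the forward edge $f$, and the backward edge $f'$. Give them the cyclic order $(\ell,f,f')$. Choose all other cyclic orders arbitrarily.

**Lemma 5.3.** The sutured manifold $M_G$ is a product.

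*Proof.* Each $P_{u^*}$ is a bigon. Remove all these bigons by isotopies. The generators that remain are the generators $\mathbf y$ of $\mathcal H_G$ that avoid their corners. One such generator is $\mathbf x_I$. We show that it is the only one.

Given $\mathbf y$, let $\varepsilon$ be the 1-cycle in $P$ that runs from $\mathbf x_I$ to $\mathbf y$ along $\alpha$-sides and returns along $\beta$-sides. Consider its class in $H_1(P)=H_1(G_0)$. Its coefficient on a directed edge of $G_0$ is the signed number of passages through $x_f$, with $u,\ell,f$ as above.

The only point of $\alpha_\ell$ available to $\mathbf y$ is $y_{u,\ell}\in\beta_f$. So $\mathbf y$ and $\mathbf x_I$ agree on $\beta_f$, and $\beta_f$ contributes nothing to $\varepsilon$. The part of $\varepsilon$ on $\alpha_f$ starts at $y_{u,f}\in P_u$. It cannot end at $x_f$, because $\beta_f$ is occupied. Hence it passes through $x_f$ either not at all, or once in the forward direction.

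Thus $[\varepsilon]$ has nonnegative coefficients on a directed graph with no directed cycles. It follows that $[\varepsilon]=0$, so $\varepsilon$ bounds a combination of the polygons. By Proposition 2.1, $\mathbf y=\mathbf x_S$ for some $S$. Avoiding both corners of $P_{u^*}$ forces $u\in S$. So $I\subset S$, and $S=I$ by maximality.

It remains to see that a balanced diagram with exactly one generator defines a product. If every $\alpha$-curve had an intersection point outside the generator, then following these points would give an alternating cycle, and hence a second generator. So some $\alpha_1$ meets the $\beta$-curves just once, say on $\beta_1$. Slide the other $\alpha$-curves over $\alpha_1$ to remove their intersections with $\beta_1$, and destabilize. The new diagram again has one generator. Repeating this removes all the curves. ∎

### Completing the diagram

Cap off $\Sigma_G$ with a disc $\Delta$. The product structure identifies the two surfaces obtained by compressing $\Sigma_G$ along $\boldsymbol\alpha$ and along $\boldsymbol\beta$, relative to their boundary. Call this surface $R$.

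On $R\cup\Delta$ choose a standard Heegaard diagram $(\boldsymbol\alpha',\boldsymbol\beta')$ of $S^3$ whose only intersection points $c_i=\alpha_i'\cap\beta_i'$ lie in $\Delta$. Lift $\boldsymbol\alpha'$ to curves on $\Sigma_G\cup\Delta$ disjoint from $\boldsymbol\alpha$, and lift $\boldsymbol\beta'$ to curves disjoint from $\boldsymbol\beta$. Then
$$\mathcal H=(\Sigma_G\cup\Delta,\ \boldsymbol\alpha\cup\boldsymbol\alpha',\ \boldsymbol\beta\cup\boldsymbol\beta')$$
is a diagram of $S^3$.

Choose a point in each component of $\Delta\setminus(\boldsymbol\alpha'\cup\boldsymbol\beta')$. Call one of them $w$, and call the set of the others $Z_0$. Let $\widetilde C$ be the Floer complex counting only discs that miss all these points. It is the associated graded complex of $\widehat{CF}(\mathcal H)$ for $a_{Z_0}$.

Puncturing $\mathcal H$ at these points defines the same sutured manifold as puncturing the standard diagram on $R\cup\Delta$. The latter has one generator. Hence
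$$H(\widetilde C)\cong\mathbb Z.\tag{5.2}$$

Put $\mathbf c=\{c_i\}$. Consider any domain from $\mathbf x_S\cup\mathbf c$ to a generator $\mathbf y$ with multiplicity zero at $w$ and on $Z_0$. It vanishes on $\Delta$, so $\mathbf c\subset\mathbf y$. Its boundary along each new curve is then a multiple of the whole curve. That multiple is zero, since the curve enters $\Delta$. So the domain is a domain of $\mathcal H_G$.

The proof of Proposition 2.1 now shows that the generators $\mathbf x_S\cup\mathbf c$ span a summand $C(G)$ of $\widetilde C$. The other generators span a complementary summand.

### Proof of Proposition 5.1

Work over $\mathbb F_q$. The cycle $I\in C(G)$ is nonzero in homology, because this is true in the quotient $C(G_1)$. By (5.2), it generates $H(\widetilde C\otimes\mathbb F_q)$, and the complementary summand is acyclic.

Let $Z_W$ consist of one point in each polygon $P_v$ with $v\in W$. Normalize so that
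$$a_{Z_0}(\mathbf x_S\cup\mathbf c)=0,\qquad a_{Z_W}(\mathbf x_S\cup\mathbf c)=-|S\cap W|.$$
Choose $N>2+\max|a_{Z_W}|$. Let $Z$ consist of $Z_W$ together with $N$ points close to each point of $Z_0$. Then $a_Z=Na_{Z_0}+a_{Z_W}$, and for $t\in\{-2,-1,0\}$,
$$\{a_Z\le t\}=\{a_{Z_0}<0\}\cup\{a_{Z_0}=0,\ a_{Z_W}\le t\}.$$

All levels of $\widetilde C$ other than level zero are acyclic. So $\{a_{Z_0}<0\}$ is acyclic, and the inclusion of $\{a_{Z_0}\le0\}$ in $\widehat{CF}(\mathcal H)$ is a quasi-isomorphism. It follows that $\{a_Z\le t\}$ carries the generator exactly when $I$ is homologous in $C(G)$ to a combination of sets with $|S\cap W|\ge-t$.

* For $t=0$ this always holds.
* For $t=-1$ it holds exactly when $I$ is zero in the homology of the quotient $C(G-W)=C(G_1-o)$. By (5.1), this means $q\ne p$.
* For $t=-2$ it never holds. A set with two elements of $W$ contains a leaf $u^*$, so it maps to zero in $C(G_1)$, where $I$ is $q$-essential.

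Therefore $\tau_p(\mathcal H,Z)=0$, and $\tau_q(\mathcal H,Z)=-1$ for $q\ne p$. ∎

### Proof of Theorem B(1)

Propositions 4.1 and 5.1 give an integer $k$ and knots $K_m$ such that
$$|\tau_p(K_m)-\tau_0(K_m)-m|\le k-1,\qquad|\tau_q(K_m)-\tau_0(K_m)|\le k-1\quad(q\ne p).$$

Suppose that a finite linear combination $\sum\lambda_q\tau_q$ vanishes. Evaluating on a trefoil gives $\sum\lambda_q=0$. Evaluating on $K_m$ then shows that $m\lambda_p$ is bounded, so $\lambda_p=0$. This holds for every prime $p$, and so $\lambda_0=0$ as well.

For $m=2k-1$ we have $\tau_p(K_m)>\tau_q(K_m)$ for all $q\neq p$. Connected sum with a trefoil of either handedness shifts all the $\tau_q$ by the same amount $\pm1$. Shifting until $\tau_p=1$ gives $J_p$. ∎

## 6. Correction terms

For a knot $K$ and $s\geq0$, let $V_s^q(K)$ be the least $n\ge0$ such that the generator of $H_0(CFK^\infty(K)\otimes\mathbb F_q)$ is represented by a cycle in $\{i\le n,\ j\le s+n\}$. Clearly
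$$V^q_{s+1}\le V^q_s\le V^q_{s+1}+1.$$
Also $V_s^q(K)=0$ implies $\tau_q(K)\le s$, by projecting to $\{i=0\}$.

For coprime $a,b>0$ and $0\le i<a$, the formula of Ni and Wu [NW, Proposition 1.6] reads
$$d_q(S^3_{a/b}(K),i)=d(S^3_{a/b}(O),i)-2\max\{V^q_{\lfloor i/b\rfloor}(K),\,V^q_{\lfloor(a+b-1-i)/b\rfloor}(K)\},\tag{6.1}$$
where $O$ is the unknot. They write it over $\mathbb F_2$, but their deduction from the integral surgery formula [OS8] works over any field. Correction terms of lens spaces do not depend on the field.

**Lemma 6.1.** Let $J$ be a knot. Let $r$ be sufficiently large, and let $g=r(r-1)/2$ be the genus of the torus knot $T=T_{r,r+1}$. Then, for all $q$ and all $s\ge0$,
$$V^q_{g+s}(J\#T)=0\iff\tau_q(J)\le s .$$

*Proof.* The forward implication follows from $\tau_q(J\#T)=\tau_q(J)+g$.

For the converse, take $r\ge2$ larger than the Alexander grading of every generator in a fixed diagram of $J$. Suppose $\tau_q(J)\le s$. The projection $\{i\le0\}\to\{i=0\}$ is an isomorphism on $H_0$. So the generator for $J$ is represented by a cycle $c=c_0+c_1$ with
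$$c_0\in\{i=0,\ j\le s\},\qquad c_1\in\{i\le-1,\ j\le r-1\}.$$
It follows that $\partial c_0=-\partial c_1$ lies in $\{i\le-1,\ j\le s\}$.

The complex of $T$ is a staircase [OS6]. Its first step consists of generating cycles $u$ at $(0,g)$ and $u'$ at $(1,g-r+1)$, and a chain $e$ at $(1,g)$ with $\partial e=u-u'$. By the Künneth formula [OS2, Theorem 7.1], the generator for $J\#T$ is represented by
$$c\otimes u-\partial(c_1\otimes e)=c_0\otimes u+c_1\otimes u'+\partial c_0\otimes e .$$
All three terms on the right lie in $\{i\le0,\ j\le g+s\}$. ∎

*Proof of Theorem B(2).* Put $L=J_p\#T$. Lemma 6.1 with $s=0$ and $s=1$ gives
$$V_g^p(L)=1,\qquad V_g^q(L)=0\quad(q\ne p).$$

We convert $V_g$ into $V_0$ by Wu's cabling argument [W]. Put $n=4g+1$, and let $L_{2,n}$ be the $(2,n)$-cable of $L$. Then
$$S^3_{2n}(L_{2,n})\cong S^3_{n/2}(L)\,\#\,\mathbb{RP}^3 .$$
The $\mathrm{Spin}^c$ structure $i=0$ on the left is self-conjugate. It therefore restricts to the unique self-conjugate structure on $S^3_{n/2}(L)$, which is $i=2g+1$. Apply (6.1) to both sides and use the additivity of $d_q$. This shows that $V_0^q(L_{2,n})-V_g^q(L)$ is independent of $q$.

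By (6.1) again, $d_q(-S^3_1(L_{2,n}))=2V_0^q(L_{2,n})$. This equals $2V^q_g(L)$ plus an even constant independent of $q$. The Poincaré sphere, suitably oriented, has $d_q=2$ for all $q$. Adding copies of it or of its reverse gives $Y_p$.

Connected sums of the $Y_p$, the Poincaré sphere and their reverses realize every sequence in the statement.

Conversely, fix $Y$. The number $d_q(Y)$ is determined by the ranks of $HF^\infty(Y;\mathbb F_q)\to HF^+(Y;\mathbb F_q)$ in a finite range of degrees independent of $q$. These ranks are computed from finitely many integer matrices. So $d_q(Y)=d_0(Y)$ for almost all $q$. ∎

## 7. Proof of Theorem C

Let $\Gamma$ be a negative definite tree of spheres with self-intersections $-b_v$. Its canonical weight function is
$$\chi(l)=\sum_v\Big(b_v\frac{l_v(l_v-1)}2+l_v\Big)-\sum_{uv\in E(\Gamma)}l_ul_v .$$
For a function on lattice points, a *sublevel complex* is the union of the unit cubes, of all dimensions, whose vertices satisfy a given upper bound. If $S_k$ is the sublevel complex $\{\chi\le k\}$, then
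$$\mathbb H^*(\Gamma,K_\Gamma)=\bigoplus_kH^*(S_k;\mathbb Z)$$
by [N2, Theorem 3.1.12].

**Lemma 7.1.** Let $f_0,\dots,f_n$ be integer-valued functions on finite intervals of integers. On the product of these intervals put
$$\Phi(x_0,\dots,x_n)=\sum_{i=0}^nf_i(x_i)-x_0\sum_{i=1}^nx_i .$$
Suppose that $\Phi>0$ at all lattice points on the boundary of this box. Then the sublevel complex $\{\Phi\le0\}$ is homotopy equivalent to a union of components of some $S_k$, for some negative definite tree.

*Proof.* Start with a vertex $v_0$ joined to $v_1,\dots,v_n$, all of self-intersection $-b$. We will attach leaves to these vertices.

First we eliminate the leaf coordinates. A leaf of self-intersection $-a$ and coordinate $y$, attached to a vertex with coordinate $t$, contributes
$$a\,y(y-1)/2+y-ty$$
to $\chi$. This is convex in $y$. Over the integers, $y=\lceil t/a\rceil$ minimizes it for both $t$ and $t+1$. Consequently, forgetting $y$ maps $S_k$ onto the sublevel complex of $\min_y\chi$, and its fibres are intervals. Such a piecewise linear map is a homotopy equivalence.

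After eliminating all leaves, we are left with $\sum_iF_i(t_i)-t_0\sum_{i\ge1}t_i$, where
$$F_i(t+1)-F_i(t)=bt+1-\sum_{\text{leaves at }v_i}\lceil t/a\rceil .$$
Put $t_i=N+x_i$, with $N$ large. It suffices to arrange that
$$F_i(N+x)=f_i(x)+\nu_iNx+\text{const}\tag{7.1}$$
on the given intervals, where $\nu_0=n$ and $\nu_i=1$ for $i\ge1$.

Write $\Delta^2f(x)=f(x+2)-2f(x+1)+f(x)$. Choose $b\ge n+2$ larger than all the values $\Delta^2f_i(x)$. Wherever $\Delta^2f_i(x)$ is defined, attach to $v_i$ exactly $b-\Delta^2f_i(x)$ leaves with $a=N+x$. Since $\Delta^2F_i(t)$ equals $b$ minus the number of leaves with $a\mid t$, the two sides of (7.1) now have the same second differences.

The first difference of the left side exceeds that of the right by a constant $(b-\nu_i)N+O(1)>0$. Attach that many further leaves with $a=N^2$. Each lowers the first difference by one on the interval, so (7.1) holds.

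At each $v_i$ we have $\sum1/a=O(1/N)$. The Schur complement of the leaves in the negated intersection matrix has diagonal entries $b-\sum1/a>n+1$, so it is strictly diagonally dominant. Hence $\Gamma$ is negative definite.

Finally, positivity on the boundary of the box separates $\{\Phi\le0\}$ from the rest of the sublevel complex. ∎

### The choice of $\Phi$

We may assume $A\ne0$. Choose a simplicial 2-complex $X$ on $\{1,\dots,n\}$ with $H^2(X)\cong A$. Adding edges does not change $H^2$, so assume that $X$ contains all edges. Let $T_1,\dots,T_m$ be its triangles, and put $L=2m+1$.

For $1\le i\le n$ and $1\le\lambda\le m$, define
$$\ell_i(\lambda)=(m+1-\lambda)^2-\mathbf 1_{i\in T_\lambda},\qquad h_i(x)=\min_{1\le\mu\le m}\big(\ell_i(\mu)+\mu x\big).$$
The numbers $s_i(\lambda)=\ell_i(\lambda)-\ell_i(\lambda+1)$, for $1\le\lambda<m$, are nonincreasing and lie in $[2,2m]$. Put $s_i(0)=L-1$ and $s_i(m)=1$. For integers $0<x<L$ we then have
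$$h_i(x)-\lambda x\le\ell_i(\lambda),\quad\text{with equality if }s_i(\lambda)\le x\le s_i(\lambda-1).\tag{7.2}$$

For a large integer $\kappa$, set
$$f_0(\lambda)=3-3\kappa-3(m+1-\lambda)^2\quad(1\le\lambda\le m),$$
$$f_i(0)=0,\qquad f_i(x)=\kappa+h_i(x)\quad(0<x<L),\qquad f_i(L)=-n\kappa .$$
Extend each function by one point at each end, with values so large that Lemma 7.1 applies. Let $\Omega\subset[1,m]\times[0,L]^n$ be the sublevel complex $\{\Phi\le0\}$.

Consider a lattice point $(\lambda,x)$. If some $x_i=L$, then $\Phi\le0$. Otherwise let $S=\{i:x_i>0\}$.

* If $|S|\le2$, then $\Phi\le0$.
* If $|S|\ge4$, then $\Phi>0$.
* If $|S|=3$, then (7.2) gives $\Phi\le3-|S\cap T_\lambda|$. Equality holds on the box $\Pi_{S,\lambda}=\prod_{i\in S}[s_i(\lambda),s_i(\lambda-1)]$.

### A homotopy retract of $\Omega$

Let $Q_S=[0,L]^S\times\{0\}$ be the coordinate face of $[0,L]^n$. Put
$$B_0=\{x\in[0,L]^n:\text{some }x_i=L\},\qquad B=B_0\cup\bigcup_{|S|\le2}Q_S,\qquad Y=B\cup\bigcup_{j=1}^mQ_{T_j}.$$
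The set $B_0$ is contractible. The cells of $(Y,B_0)$ are the $Q_S$ with $S$ a face of $X$ or empty. Its cellular chain complex is the augmented chain complex of $X$, shifted by one. Hence $H^3(Y)\cong H^2(X)\cong A$.

The description of the lattice points shows that
$$Y':=([1,m]\times B)\cup\bigcup_j(\{j\}\times Q_{T_j})\ \subset\ \Omega\ \subset\ [1,m]\times\Big(B\cup\bigcup_{|S|=3}Q_S\Big).$$
The projection $Y'\to Y$ is a homotopy equivalence. We extend it to $\Omega$.

Let $S$ be a triple that is not a triangle of $X$. Define a piecewise linear path $\gamma_S$ in the interior of $Q_S$ by
$$\gamma_S(\lambda+\tfrac12)=(s_i(\lambda))_{i\in S},\qquad 0\le\lambda\le m.$$
For $|t-\lambda|\le\frac12$ we have $\gamma_S(t)\in\Pi_{S,\lambda}$. So the smallest cube containing $(t,\gamma_S(t))$ has a vertex at which $\Phi=3-|S\cap T_\lambda|>0$. Thus the graph of $\gamma_S$ misses $\Omega$.

On $\Omega\cap([1,m]\times Q_S)$, send $(t,x)$ to the radial projection of $x$ from $\gamma_S(t)$ onto $\partial Q_S\subset B$. On $\Omega\cap([1,m]\times Y)$, use the ordinary projection. These maps agree on overlaps, and define a map $\Omega\to Y$ extending $Y'\to Y$.

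Hence $A\cong H^3(Y)$ is a direct summand of $H^3(\Omega)$. By Lemma 7.1, it is a direct summand of $\mathbb H^3(\Gamma,K_\Gamma)$. ∎
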